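\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\dil}{\mathsf{d}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\tr}{\operatorname{tr}}

\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\title{Lattice realization of unitary Segal CFTs}
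\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that every unitary conformal field theory in the sense of Segal which admits a conformal boundary condition is the scaling limit of a reflection positive vertex model on the square lattice, with finitely many states per edge. Torus partition functions, correlation functions and the low-lying spectrum of the transfer matrix all converge, and the limit survives small perturbations once finitely many parameters are adjusted. For a theory with no given boundary condition, the same holds for its product with its mirror image. We assume no integrability, rationality or free field description. The main tool is an exact renormalization map, built from the sewing axiom, for which the given theory is a fixed point with compact derivative.
\end{abstract}

\tableofcontents

\section{Introduction}

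Segal's definition of conformal field theory \cite{Seg04} mirrors the structure of statistical mechanics. A lattice model assigns to a region a vector indexed by boundary configurations, and sewing regions together contracts these vectors. Segal's axioms keep the vectors and the sewing law, discard the lattice, and add conformal invariance. Considerable effort has gone into constructing such theories directly in the continuum: for the free fermion by Tener \cite{Ten17}, for Liouville theory in \cite{GKRV21}, and in genus zero for conformal nets in \cite{HT26}.

The purpose of this paper is to show that the lattice can be put back. Apart from a boundary condition, Segal's axioms already force a theory to be the scaling limit of a model with finitely many states.

Lattice realizations are known for free fermions and bosons \cite{Ken01,CHI15,OS23}, including certain small non-integrable perturbations \cite{GGM12,GMT17}. For a general theory their existence is a long-standing expectation, and \cite{Jon18,ZW18} discuss the difficulties. Chiral theories are obstructed by the gravitational anomaly \cite{HOW21,JST26}, so one considers theories with equal left and right central charges. The work closest to ours is that of Brehm and Runkel \cite{BR22,BR24}. They punch a periodic array of holes in a CFT, cut between the holes, and truncate the state spaces of the cuts. Related tensor networks appear in \cite{CCGH25,KS17}. These constructions recover the theory when the truncation is removed. To our knowledge, it has remained open whether a \emph{fixed} finite truncation can be made to have the original theory as its scaling limit. Our models are those of Brehm and Runkel, with a small correction inserted in each cell.

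Here is a description of the results. A \emph{vertex model} with $q$ states is a tensor $A\in(\C^q)^{\otimes4}$. Its partition function $Z^A(T)$ on a torus $T=\R^2/\Lambda$, with $\Lambda\subset\Z^2$, is obtained by placing $A$ at each point of $\Z^2/\Lambda$ and contracting along the edges. Replacing $A$ by tensors $O_i$ at vertices $x_i$ gives the unnormalized correlation function $Z^A(T;O_1(x_1)\cdots O_k(x_k))$. We call $A$ \emph{symmetric} if it is invariant under rotation by $\pi/2$ and is conjugated by reflections. In that case the model is reflection positive, and its row-to-row transfer matrix is Hermitian.

Let $Z$ be a unitary Segal CFT of central charge $c$ with a boundary condition (Definition \ref{defCFT}). Write $0=\Delta_0<\Delta_1\le\Delta_2\le\cdots$ for its scaling dimensions, repeated with multiplicity. We call a point \emph{dyadic} if it lies in $\Z[\frac12]^2$, and a torus $\R^2/\Lambda$ dyadic if $\Lambda\subset\Z[\frac12]^2$.

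\begin{thmalpha}\label{thmA}
Fix $p>0$ and a finite set of scaling fields of $Z$. There are an integer $q$, a symmetric tensor $A\in(\C^q)^{\otimes4}$, and a tensor $O_\phi\in(\C^q)^{\otimes 4}$ for each of the chosen fields $\phi$, with the following properties.
\begin{enumerate}
\item (Partition functions) For every dyadic torus $T$, we have $Z^A(2^nT)=Z(T)+O(2^{-pn})$ as $n\to\infty$.
\item (Correlation functions) Let $\phi_1,\dots,\phi_k$ be among the chosen fields, and let $x_1,\dots,x_k$ be distinct dyadic points of a dyadic torus $T$. Then
$$
2^{n\sum_i\Delta(\phi_i)}\,Z^A\big(2^nT;O_{\phi_1}(2^nx_1)\cdots O_{\phi_k}(2^nx_k)\big)=Z\big(T;\phi_1(x_1)\cdots\phi_k(x_k)\big)+O(2^{-pn}).
$$
\item (Spectrum) Let $\mu_0(n),\mu_1(n),\dots$ be the eigenvalues of the transfer matrix on a ring of $n$ sites, in order of decreasing modulus. For every $i$, as $n\to\infty$ through even integers,
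$$
-\frac{n}{2\pi}\log\abs{\mu_i(n)}\to\Delta_i-\frac{c}{12}.
$$
\item (Universality) There are symmetric tensors $B_1,\dots,B_N$ such that, for every symmetric $\tilde A$ close enough to $A$, some tensor $\tilde A+\sum s_iB_i$ with $s_i\in\R$ again satisfies (1)--(3), for suitable $O_\phi$. The number $N$ is fixed before the truncation is chosen, and does not grow when $q$ is increased.
\end{enumerate}
\end{thmalpha}

The boundary condition is needed only to cut the plane into cells. The product of any theory with its mirror image has a boundary condition, given by folding, and this yields a statement about all closed theories.

\begin{thmalpha}\label{thmB}
Let $Z$ be any closed unitary Segal CFT. Then Theorem \ref{thmA} applies to the product of $Z$ with its mirror image. In particular, the normalized correlation functions of any finite set of scaling fields of $Z$, at dyadic points of rectangular dyadic tori, are scaling limits of normalized correlation functions of a symmetric vertex model with finitely many states.
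\end{thmalpha}

The proof regards the truncated model as the CFT perturbed by a dilute gas of extended defects. In Section \ref{secPolymers} we define a renormalization map on such gases. The bookkeeping is the polymer method of Brydges and Yau \cite{BY90,Bry09}, with the Gaussian integral replaced by the sewing axiom. Amplitudes are Hilbert--Schmidt, so the derivative of this map is compact, and only finitely many directions fail to contract at any prescribed rate. In Section \ref{secModel} we show that a correction inside each cell can cancel these directions exactly. Cancelling extra directions to speed up convergence is Symanzik's idea \cite{Sym83}. A different program for rigorous renormalization of vertex models was begun by Kennedy and Rychkov \cite{KR22}.

The analytic input is that the norm of the amplitude of a region grows at most exponentially with its area. We deduce this from unitarity in Section \ref{secEstimates}, by punching holes in the region and cutting its double into pieces of bounded size.

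We note the limits of these results. The weights of $A$ are complex numbers and need not be positive. We give no numerical bound on $q$, and we do not identify the scaling limit of any previously studied model. We take the CFT as given and do not verify the axioms for particular theories here. Finally, we treat only theories which do not require spin structures.

\section{Background}\label{secBackground}

\subsection{Segal CFTs with a boundary condition}

A \emph{surface} will be a compact oriented Riemannian surface with corners, whose boundary is divided into a \emph{physical} part and a \emph{state} part $\partial_s\Sigma$. The state part is a disjoint union of circles and intervals. The corners are the endpoints of these intervals, and each corner has a neighborhood which is a flat quadrant. We allow finitely many disjoint compact smooth curves in the interior across which the metric is only continuous, being smooth up to them from either side. This class of surfaces is closed under isometric sewing, and conformal welding gives each of them a conformal structure. A \emph{similarity} is a diffeomorphism which multiplies the metric of each component by a constant.

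\begin{Definition}\label{defCFT}
A \emph{unitary Segal CFT with a boundary condition}, of central charge $c$, assigns a separable Hilbert space $\H(\Gamma)$ to every compact oriented Riemannian $1$-manifold $\Gamma$. Orientation preserving similarities act functorially by unitaries, disjoint unions go to tensor products, and orientation reversal goes to complex conjugation. It also assigns an \emph{amplitude} $Z(\Sigma)\in\H(\partial_s\Sigma)$ to every surface, subject to the following axioms.
\begin{enumerate}
\item (Unitarity) An orientation preserving or reversing isometry $\Sigma\to\Sigma'$ carries $Z(\Sigma)$ to $Z(\Sigma')$. In the second case it acts antiunitarily.
\item (Sewing) If $\Sigma$ is obtained by sewing $\Sigma_1$ to $\Sigma_2$ isometrically along a possibly empty union $\Gamma$ of state components, then $Z(\Sigma)$ is the contraction of $Z(\Sigma_1)\otimes Z(\Sigma_2)$ over $\H(\Gamma)$.
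\item (Conformal invariance) A conformal diffeomorphism $\Sigma\to\Sigma'$ which is a similarity on $\partial_s\Sigma$ carries $Z(\Sigma)$ to a positive multiple of $Z(\Sigma')$. If $\Sigma$ has no physical boundary and $s\Sigma$ denotes $\Sigma$ with lengths multiplied by $s$, then $Z(s\Sigma)=s^{c\chi(\Sigma)/6}Z(\Sigma)$.
\item (Vacuum) The flat cylinder of circumference $2\pi$ and height $t$ acts on $\H(S^1)$ by $e^{-t(H-c/12)}$, where $H\ge0$ is self-adjoint. The kernel of $H$ is spanned by the amplitude $\Omega\ne0$ of the unit disk.
\item (Non-degeneracy) An annulus bounded by two state circles acts by an operator with dense image. A disk whose boundary is physical has non-zero amplitude.
\end{enumerate}
A \emph{closed} unitary Segal CFT is defined in the same way, with no intervals and no physical boundaries.
\end{Definition}

\begin{Remark}
These are the axioms of \cite{Seg04}, with open boundaries as in \cite{MS06}. Using a metric to fix the scalar ambiguity in the amplitudes is standard \cite{Gaw99}. For the Cardy theories of rational vertex operator algebras, such as the minimal and WZW models, the algebraic part of this structure is constructed in \cite{FFRS06} and convergence of sewing is proved in \cite{Gui24}. We do not use those results.
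\end{Remark}

An amplitude may be read as a Hilbert--Schmidt operator between any two complementary sets of state components. In particular $H$ has discrete spectrum with finite multiplicities. Its eigenvectors are the \emph{scaling fields}, and its eigenvalues are the scaling dimensions. Since $\norm{xy}_2\le\norm{x}_2\norm{y}_2$, induction gives the following inequality.

\begin{Lemma}\label{lemNetwork}
Let $u_1,\dots,u_n$ be vectors in tensor products of Hilbert spaces. Contract some pairs of factors, each pair belonging to two different $u_i$. The result has norm at most $\prod\norm{u_i}$.
\end{Lemma}

\subsection{States on flat regions}

A \emph{region} is a compact subsurface $U$ of the plane or of a flat torus, with smooth boundary, all of it state boundary. Put $\H_U=\H(\partial U)$. If $U_1,\dots,U_n$ are disjoint regions in the interior of $U$, then the amplitude of $U\setminus\bigcup\mathring U_i$ is a Hilbert--Schmidt operator
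$$
m_U:\H_{U_1}\otimes\cdots\otimes\H_{U_n}\to\H_U .
$$
For $n=0$ this is the vector $Z(U)$. If $U$ is a whole torus then $\H_U=\C$, and if moreover $U_1=U$ we take $m_U=1$. By the sewing axiom, these products are associative.

Let $\dil_s:\H_U\to\H_{sU}$ be $s^{c\chi(U)/6}$ times the unitary induced by dilation. By conformal invariance and additivity of $\chi$, the maps $\dil_s$ commute with the products.

Let $D_\rho$ be the disk of radius $\rho$ about the origin. By axioms (3) and (4), the product $\H_{D_\rho}\to\H_{D_{\rho'}}$ is a positive multiple of $(\rho/\rho')^H$. It carries $\rho^{c/6}\Omega$ to $\rho'^{\,c/6}\Omega$, which determines the multiple. For a scaling field $\phi$ of dimension $\Delta$, put $\phi_\rho=\rho^{c/6-\Delta}\phi\in\H_{D_\rho}$. Then
\begin{equation}\label{eqField}
m_{D_{\rho'}}(\phi_\rho)=\phi_{\rho'},\qquad \dil_s\phi_\rho=s^{\Delta}\phi_{s\rho}.
\end{equation}
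The correlation function $Z(T;\phi_1(x_1)\cdots\phi_k(x_k))$ is $m_T$ applied to the vectors $(\phi_i)_\rho$, translated to the points $x_i$. It is independent of the small radius $\rho$. Dilating $T$ and the $x_i$ by $s$ multiplies it by $s^{-\sum\Delta(\phi_i)}$.

\section{Polymers and their renormalization}\label{secPolymers}

\subsection{Notation and definitions}

We fix $L=16$ and $\delta=1/100$, and write $G$ for the symmetry group of a square centered at the origin. Distances are measured in the supremum norm. The letter $C$ denotes constants which may change from line to line.

A \emph{grid} is the plane, or a torus $\R^2/\Lambda$ with $\Lambda\subset\Z^2$ and no non-zero period shorter than $4$. Its \emph{vertices} are the integer points, and its \emph{blocks} are the closed unit squares with integer corners. Its \emph{cells} are the closed unit squares centered at vertices, and the sides of cells are called \emph{walls}. Thus each wall joins the centers of two adjacent blocks.

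A \emph{polymer} $X$ is a non-empty connected finite union of blocks, and $\abs X$ is the number of its blocks. Blocks which share only a corner count as connected. Traversing a spanning tree shows that $X$ is the range of a walk through $2\abs X-1$ blocks, starting from any given one. Hence at most $64^n$ polymers of size $n$ contain a given block.

Let $N(X)$ be the region obtained from the $\delta$-neighborhood of $X$ by rounding each corner within distance $\delta/10$, according to a fixed $G$-invariant rule. Disjoint polymers have disjoint neighborhoods.

For a polymer $X$ in the grid $LT$, let $\overline X$ be the smallest polymer in $T$ such that $X\subset L\overline X$. Then $N(X)$ lies in the interior of $LN(\overline X)$. The walk through $X$ splits into at most $\abs X/8+1$ strings of at most $L$ blocks, and each string contributes at most four blocks to $\overline X$. Therefore
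\begin{equation}\label{eqShrink}
\abs{\overline X}\le\tfrac12\abs X+4 .
\end{equation}

\begin{Definition}
An \emph{activity} on a grid is a family $K=(K(X))_X$ indexed by polymers, with $K(X)\in\H_{N(X)}$. For $a\ge1$ put
$$
\norm K_a=\sup_{\text{blocks }b}\ \sum_{X\supset b}a^{\abs X}\norm{K(X)}.
$$
On a toroidal grid $T$, the \emph{partition function} of $K$ is
$$
\cZ_T(K)=\sum_{\{X_1,\dots,X_n\}}m_T\big(K(X_1)\otimes\cdots\otimes K(X_n)\big),
$$
where the sum is over all sets of pairwise disjoint polymers, including the empty set.
\end{Definition}

The activity $K=0$ is the CFT itself, in the sense that $\cZ_T(0)=Z(T)$.

\subsection{The renormalization map}

For an activity $K$ on $LT$, define an activity $R(K)$ on $T$ by the finite sum
\begin{equation}\label{eqR}
R(K)(Y)=\sum_{\{X_1,\dots,X_n\}}\dil_{1/L}\,m_{LN(Y)}\big(K(X_1)\otimes\cdots\otimes K(X_n)\big),
\end{equation}
taken over sets of pairwise disjoint polymers with $\overline X_1\cup\cdots\cup\overline X_n=Y$. Group the polymers in a term of $\cZ_{LT}(K)$ according to the connected components of $\bigcup\overline X_i$. Polymers in different groups are automatically disjoint, so associativity gives
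\begin{equation}\label{eqInvariance}
\cZ_{LT}(K)=\cZ_T(R(K)).
\end{equation}

The following estimate is proved in Section \ref{secEstimates}.

\begin{Proposition}\label{propStability}
There is a constant $C_0\ge1$ such that, on every grid, each operator $\dil_{1/L}m_{LN(Y)}$ occurring in \eqref{eqR} has Hilbert--Schmidt norm at most $C_0^{\abs Y}$.
\end{Proposition}

From now on $a=800C_0$ and $\epsilon_0=a^{-8}L^{-2}$. We write $\norm K$ for $\norm K_a$.

\begin{Proposition}\label{propAnalytic}
The map $R$ is analytic on the ball $\norm K<\epsilon_0$, with values in activities of finite $\norm{\,\cdot\,}_{2a}$ norm, and $\norm{R(K)}_{2a}\le1$ there. Each of its derivatives is bounded on the ball $\norm K\le\epsilon_0/2$, uniformly in the grid.
\end{Proposition}

\begin{proof}
For each term of \eqref{eqR}, the inequality \eqref{eqShrink} gives
$$
(2aC_0)^{\abs Y}=400^{-\abs Y}a^{2\abs Y}\le400^{-\abs Y}\prod_i a^{8+\abs{X_i}} .
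$$
Every $X_i$ lies in $LY$, which has $L^2\abs Y$ blocks. Thus for $\norm K\le\epsilon_0$,
$$
(2a)^{\abs Y}\norm{R(K)(Y)}\le400^{-\abs Y}\sum_{n\ge1}\frac1{n!}\big(a^8L^2\abs Y\norm K\big)^n\le(e/400)^{\abs Y}.
$$
The sum over polymers $Y$ containing a given block is at most $\sum_{n\ge1}(64e/400)^n<1$. The same bound holds for each multilinear term of $R$, evaluated on arguments of norm at most $\epsilon_0$. So the power series of $R$ converges in norm on the open ball, and the Cauchy estimates bound the derivatives.
\end{proof}

We will often use the gain from $a$ to $2a$ in the following form:
\begin{equation}\label{eqGain}
\text{if $K(X)=0$ whenever $\abs X<n$, then }\norm K\le2^{-n}\norm K_{2a}.
\end{equation}

\subsection{The linearization}

Let $X_0=[-1,1]^2$, which is a polymer in the plane with $\overline X_0=X_0$. We use two Banach spaces of activities on the plane.
\begin{itemize}
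\item $B$ consists of the activities invariant under $\Z^2$ and $G$. Reflections act antilinearly, so this is a real Banach space.
\item $B_*$ consists of the activities supported on polymers which contain $X_0$.
\end{itemize}
In both spaces the norm is of $\ell^1$ type, so activities supported on polymers of bounded size are dense. The map $R$ preserves $B$, and its derivative $DR(K)$ preserves $B_*$ for every $K$. Let $\cL$ and $\cL_*$ be the restrictions of $DR(0)$ to $B$ and $B_*$. Explicitly,
$$
(DR(0)K)(Y)=\sum_{\overline X=Y}\dil_{1/L}\,m_{LN(Y)}(K(X)).
$$

\begin{Proposition}\label{propCompact}
The operators $\cL$ and $\cL_*$ are compact.
\end{Proposition}

\begin{proof}
Discard the values on polymers $Y$ with $\abs Y\ge n$. What remains is built from finitely many Hilbert--Schmidt operators, counted up to translation in the case of $B$. By Proposition \ref{propAnalytic} and \eqref{eqGain}, the discarded part has operator norm $O(2^{-n})$.
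\end{proof}

Let $D=D_{\delta/2}$. For each of the fifteen polymers $X\subset X_0$, the region $N(X)$ is a disk containing $D$ in its interior. Let $\cW=\bigoplus_{X\subset X_0}\H_D$, with the maximum norm. Given a bounded family $\bw=(w^v)$ of elements of $\cW$ indexed by the vertices of a grid, define an activity
$$
\iota(\bw)(Y)=\sum_{X+v=Y}m_{N(Y)}\big(w^v_X\text{ translated to }D+v\big).
$$
We have $\norm{\iota(\bw)}\le C\sup_v\norm{w^v}$. We identify $w\in\cW$ with the constant family, so that $\iota$ maps the fixed subspace $\cW^G$ into $B$. For $\zeta\in\H_D$, let $\iota_*(\zeta)\in B_*$ be the activity with value $m_{N(X_0)}(\zeta)$ on $X_0$ and no other non-zero values.

If $\phi$ is a scaling field of dimension $\Delta$, then \eqref{eqField} shows that
\begin{equation}\label{eqEigen}
\Phi:=\iota_*(\phi_{\delta/2})\quad\text{satisfies}\quad\cL_*\Phi=L^{-\Delta}\Phi.
\end{equation}

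The next proposition says that insertions in the small disk $D$ reach every slowly contracting direction.

\begin{Proposition}\label{propTransversal}
Let $\Pi$ be the spectral projection of $\cL$ for the eigenvalues of modulus greater than some $\theta>0$. Then $\Pi\iota(\cW^G)=\Pi B$. Similarly $\Pi_*\iota_*(\H_D)=\Pi_*B_*$ for any such spectral projection $\Pi_*$ of $\cL_*$.
\end{Proposition}

\begin{proof}
Let $B^{(n)}\subset B$ consist of the activities supported on polymers of size at most $n$. Let $B'\subset B$ consist of those supported on translates of polymers in $X_0$. Since $\Pi B$ is finite-dimensional, it equals $\Pi B^{(n)}$ for some $n$.

If $X$ lies in a square of side $s$, then $\overline X$ lies in a square of side $\lceil(s-1)/L\rceil+1$. Hence $\cL^jB^{(n)}\subset B'$ for large $j$. As $\cL$ is invertible on $\Pi B$, we get
$$
\Pi B=\cL^j\Pi B^{(n)}=\Pi\cL^jB^{(n)}\subset\Pi B'.
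$$
For $X\subset X_0$, the annulus $N(X)\setminus\mathring D$ acts with dense image, by axiom (5). Averaging over $G$, we see that $\iota(\cW^G)$ is dense in $B'$. So $\Pi\iota(\cW^G)$ is a dense subspace of the finite-dimensional space $\Pi B$, and hence equals it.

The argument for $B_*$ is the same, since iterating $X\mapsto\overline X$ takes any polymer containing $X_0$ to $X_0$.
\end{proof}

\section{The lattice model}\label{secModel}

\subsection{Definition of the model}

Let $Q$ be the square $[-\delta,\delta]^2$ with its corners rounded as above, and let $0<r<1/4$. Let $b_r\in\H_Q$ be the amplitude of $Q\setminus r\mathring Q$, where the inner boundary is physical. A small hole is almost invisible, in the following sense.

\begin{Lemma}\label{lemHole}
There are real numbers $g_r\ne0$ such that $\beta_r:=g_r^{-1}b_r-Z(Q)$ tends to $0$ as $r\to0$.
\end{Lemma}

\begin{proof}
Cut along the circles of radii $2r\delta$ and $\delta/2$. The innermost piece is a dilate of a fixed surface. So $b_r$ is a positive multiple of $m_Q((4r)^Hb)$, where $b\in\H(S^1)$ is a fixed vector and $\H_D$ is identified with $\H(S^1)$. By axiom (4), $(4r)^Hb$ converges to $\norm\Omega^{-2}\langle b,\Omega\rangle\Omega$. The number $\langle b,\Omega\rangle$ is the amplitude of a disk with physical boundary. It is non-zero by axiom (5), and real because this disk has a reflection symmetry. Finally, $m_Q(\Omega)$ is a positive multiple of $Z(Q)$.
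\end{proof}

The \emph{tile} $P$ is the cell about the origin, with a copy of $r\mathring Q$ removed about each of its four corners. The curved edges are physical, and what remains of the four walls is state boundary. Let $\H_o$ be the Hilbert space of an interval. Flipping the interval gives an antiunitary involution $\Theta$ of $\H_o$. In an orthonormal basis fixed by $\Theta$, sewing two intervals is the usual contraction of indices.

For $\xi\in\H_D$, let $P(\xi)\in\H_o^{\otimes4}$ be the contraction of $Z(P\setminus\mathring D)$ with $\xi$. Choose a finite rank projection $E$ on $\H_o$ which commutes with $\Theta$. Such projections exist converging strongly to $1$. Put $q=\operatorname{rank}E$, and identify $E\H_o$ with $\C^q$ by an orthonormal basis fixed by $\Theta$.

\begin{Definition}
For $w\in\cW$ and $A'\in(\C^q)^{\otimes4}$, set
\begin{equation}\label{eqModel}
A(w)=g_r^{-1}\Big(E^{\otimes4}P\Big(Z(D)+\sum_{X\subset X_0}w_X\Big)+A'\Big)\in(\C^q)^{\otimes4}.
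\end{equation}
\end{Definition}

The term $A'$ is included only for the sake of the universality statement. If $w\in\cW^G$ and $A'$ is symmetric, then $A(w)$ is symmetric by axiom (1). With the indices in cyclic order, this means
$$
A_{ijkl}=A_{jkli}=\overline{A_{ilkj}}.
$$

\subsection{The polymer expansion}

\begin{Proposition}\label{propExpansion}
There is a constant $C_1$ with the following property. For every small enough $\sigma>0$ we can choose $r$, then any $E$ close enough to $1$ in the strong topology, and then $\tau>0$, so that the statements below hold whenever $\norm{A'}\le\tau$. On every grid, and for every family $\bw$ with $\sup_v\norm{w^v}\le2\sigma$, there is an activity $K_0(\bw)$ such that:
\begin{enumerate}
\item on a torus $T$, the model with tensor $A(w^v)$ at the vertex $v$ has partition function $\cZ_T(K_0(\bw))$;
\item $K_0(\bw)(X)$ is a polynomial in the $w^v_{X'}$ with $X'+v\subset X$, given by a local rule which commutes with translations, and with $G$ if $A'$ is symmetric;
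\item $K_0$ is analytic in $\bw$, and $\norm{K_0(\bw)-\iota(\bw)}\le C_1\sigma^2$.
\end{enumerate}
\end{Proposition}

\begin{proof}
The partition function is a contraction of tiles, with $E$ inserted on each wall. We assign the factors $g_r^{-1}$ to the holes, as there is one hole per tile. Now expand as follows, recording each non-trivial choice as a \emph{defect} which carries a polymer as its \emph{label}.

At each vertex $v$, choose either the term $Z(D)$ of \eqref{eqModel}, or one of the terms $w^v_X$, or the term $A'$. The second choice is a \emph{disk defect}, with label $X+v$. The third is a \emph{tile defect}, with label $X_0+v$.

On each wall, write $E=1+(E-1)$. The term $1$ sews the wall. The term $E-1$ is a \emph{wall defect}, labelled by the two blocks whose centers the wall joins.

Call a hole \emph{pinned} if it is an end of a wall defect or a corner of a tile defect. Around every other hole all four walls have been sewn, so we may cut along $\partial Q$ and write $g_r^{-1}b_r=Z(Q)+\beta_r$. The term $Z(Q)$ fills the hole. The term $\beta_r$ is a \emph{hole defect}, labelled by the block containing it.

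Thus the terms of the expansion are indexed by sets $\cS$ of defects, with at most one defect at each vertex and no hole defect at a pinned hole. These restrictions only involve defects whose labels intersect. Outside the union of the labels, the surface is the original flat torus with no holes or cuts.

If the labels of $\cS$ have connected union $X$, let $k(\cS)\in\H_{N(X)}$ be the amplitude of $N(X)$ with the defects of $\cS$ inserted. This includes the pinned holes, each with its factor $g_r^{-1}$. Inserting $E-1$ means cutting the wall and contracting with $E$, and then subtracting the uncut amplitude. Define $K_0(\bw)(X)=\sum k(\cS)$, summed over the sets $\cS$ whose labels have union $X$. Statement (1) follows from the sewing axiom, and (2) is clear.

We prove in Section \ref{secEstimates} that
\begin{equation}\label{eqDefectBound}
\norm{k(\cS)}\le C^{\abs X}\,\big(C_r\kappa^{1/8}\big)^{n_1}\big(C_r\norm{A'}\big)^{n_2}\norm{\beta_r}^{n_3}\prod_{\text{disk defects}}\norm{w^v_{X'}}.
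\end{equation}
Here $n_1,n_2,n_3$ count the wall, tile and hole defects. The constant $C$ is independent of $r$ and $E$, the constant $C_r$ is independent of $E$, and $\kappa=\kappa(r,E)\to0$ as $E\to1$ with $r$ fixed.

Choose $r$ so that $\norm{\beta_r}\le\sigma^2$. Then choose $E$ so that $C_r\kappa^{1/8}\le\sigma^2$, and $\tau$ so that $C_r\tau\le\sigma^2$. Each label has at most four blocks and meets the labels of boundedly many possible defects. So $\abs X\le4\abs\cS$, and there are at most $C^n$ sets $\cS$ of $n$ defects whose labels have connected union containing a given block.

The sets consisting of a single disk defect contribute exactly $\iota(\bw)$. All other sets contribute at most $C\sigma^2+\sum_{n\ge2}(C\sigma)^n$ in norm. This proves (3).
\end{proof}

\subsection{Tuning}

We use the following version of the Lyapunov--Perron argument for stable manifolds.

\begin{Lemma}\label{lemTuning}
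Let $\mathcal K$ be a compact operator on a real Banach space $\mathcal B$, with no complex eigenvalue of modulus $\theta\in(0,1)$. Let $\Pi$ be its spectral projection for the eigenvalues of modulus greater than $\theta$. Let $\iota:W\to\mathcal B$ be a linear map from a finite-dimensional normed space, such that $\Pi\iota:W\to\Pi\mathcal B$ is bijective. Then there is $\eta>0$ with the following property.

Suppose $s>0$, and $h$ and $f_0,f_1,\dots$ are $\eta$-Lipschitz maps into $\mathcal B$, defined on the closed balls of radius $s$ in $W$ and $\mathcal B$ respectively. Suppose $\norm{h(0)}\le\eta s$ and $\norm{f_j(0)}\le\eta s\theta^j$. Then there is $w\in W$ with $\norm w\le s$ such that the sequence
$$
x_0=\iota w+h(w),\qquad x_{j+1}=\mathcal Kx_j+f_j(x_j)
$$
is defined for all $j$ and satisfies $\norm{x_j}\le s\theta^j$.
\end{Lemma}

\begin{proof}
Give sequences the norm $\sup_j\theta^{-j}\norm{x_j}$, and give pairs the maximum norm. When $h$ and the $f_j$ are constant, a solution is given by
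\begin{gather*}
\Pi x_j=-\sum_{i\ge j}\mathcal K^{j-i-1}\Pi f_i,\qquad w=(\Pi\iota)^{-1}(\Pi x_0-\Pi h),\\
(1-\Pi)x_j=\mathcal K^j(1-\Pi)(\iota w+h)+\sum_{i<j}\mathcal K^{j-i-1}(1-\Pi)f_i .
\end{gather*}
The spectra of $\mathcal K$ on the images of $\Pi$ and $1-\Pi$ lie strictly outside and strictly inside the circle of radius $\theta$. So these formulas define a bounded linear operator $S:(h,(f_j))\mapsto(w,(x_j))$.

Take $\eta=(2\norm S+2)^{-1}$. Then $(w,(x_j))\mapsto S\big(h(w),(f_j(x_j))\big)$ is a contraction of the closed ball of radius $s$. Its fixed point is the required solution.
\end{proof}

Now fix $p$ and the finite set of fields from Theorem \ref{thmA}, and put $\lambda_\phi=L^{-\Delta(\phi)}$. Choose $\theta\in(0,L^{-p}]$ which is not the modulus of an eigenvalue of $\cL$ or of any $\lambda_\phi^{-1}\cL_*$. By Proposition \ref{propTransversal}, there are finite-dimensional subspaces $W\subset\cW^G$ and $W_\phi\subset\H_D$ such that Lemma \ref{lemTuning} applies to $(\cL,\iota|_W)$ and to each $(\lambda_\phi^{-1}\cL_*,\iota_*|_{W_\phi})$. These choices do not involve $\sigma$, $r$ or $E$.

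\begin{Proposition}\label{propTuned}
Let $\sigma$ be small enough, choose $r,E,\tau$ as in Proposition \ref{propExpansion}, and let $A'$ be symmetric with $\norm{A'}\le\tau$.
\begin{enumerate}
\item There is $w\in W$ with $\norm w\le\sigma$ such that the activities $K_j=R^j(K_0(w))$ on the plane satisfy $\norm{K_j}\le\sigma\theta^j$.
\item For $\zeta\in\H_D$, let $J_0(\zeta)\in B_*$ be the derivative of $K_0$ at $w$ in the direction which adds $\zeta$ to $w^0_{X_0}$. Put $J_{j+1}(\zeta)=DR(K_j)J_j(\zeta)$. Then for each chosen field $\phi$ there is $\zeta_\phi\in\H_D$ such that
$$
\norm{\lambda_\phi^{-j}J_j(\zeta_\phi)-\Phi}\le\theta^j\quad\text{for all }j,
$$
where $\Phi$ is as in \eqref{eqEigen}.
\end{enumerate}
\end{Proposition}

\begin{proof}
For (1), apply Lemma \ref{lemTuning} with $s=\sigma$, $h=K_0-\iota$ and $f_j=R-\cL$. We have $\norm{h(0)}\le C_1\sigma^2$ and $f_j(0)=0$. By Propositions \ref{propExpansion} and \ref{propAnalytic} and the Cauchy estimates, $h$ and $f_j$ are $C\sigma$-Lipschitz on the balls of radius $\sigma$. So the hypotheses hold for small $\sigma$.

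For (2), write $\zeta=\phi_{\delta/2}+u$ with $u\in W_\phi$, and put $x_j=\lambda_\phi^{-j}J_j(\zeta)-\Phi$. By \eqref{eqEigen}, we have $x_0=\iota_*u+h(u)$ and $x_{j+1}=\lambda_\phi^{-1}\cL_*x_j+f_j(x_j)$, where
$$
h(u)=(J_0-\iota_*)(\phi_{\delta/2}+u),\qquad f_j(x)=\lambda_\phi^{-1}\big(DR(K_j)-DR(0)\big)(\Phi+x).
$$
The Cauchy estimates give $\norm{J_0-\iota_*}\le C\sigma$ and $\norm{DR(K_j)-DR(0)}\le C\sigma\theta^j$. So for small $\sigma$, Lemma \ref{lemTuning} applies with $s=1$.
\end{proof}

The tensors of Theorem \ref{thmA} are
$$
A=A(w),\qquad O_\phi=g_r^{-1}E^{\otimes4}P(\zeta_\phi).
$$

\subsection{Convergence}

\begin{Theorem}\label{thmConvergence}
If $\sigma$ is small enough, then $A$ and the $O_\phi$ satisfy (1) and (2) of Theorem \ref{thmA}.
\end{Theorem}

\begin{proof}
Statement (1) is the case $k=0$ of (2). Write $\lambda_i,\zeta_i,\Phi_i,O_i$ for the data attached to $\phi_i$.

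Dilating $T$ and the $x_i$ by a power of $2$ changes both sides of (2) consistently. So we may assume that $T$ is a grid and the $x_i$ are vertices. We may also assume that the non-zero periods of $T$ and the distances between the $x_i$ are at least $d$, where $d\ge8$ is a large number chosen below. Finally, we need only consider the dilates $L^nT$, since every power of $2$ is a power of $L$ times $1$, $2$, $4$ or $8$.

We work over the algebra $\C[t_1,\dots,t_k]/(t_1^2,\dots,t_k^2)$. The norm of an activity over this algebra is the sum of the norms of its coefficients, and $R$ and $K_0$ extend to such arguments by Taylor's formula. Let $\mathsf s$ be the substitution $t_i\mapsto\lambda_i^{-1}t_i$.

On $L^nT$, let $\bw$ be the constant family $w$, with $t_i\zeta_i$ added to the $X_0$ component at the vertex $L^nx_i$. The tensor at that vertex is then $A+t_iO_i$. Define activities $F_j$ on $L^{n-j}T$, for $0\le j\le n$, by
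$$
F_0=K_0(\bw),\qquad F_{j+1}=\mathsf sR(F_j).
$$
By Proposition \ref{propExpansion} and \eqref{eqInvariance}, the coefficient of $t_1\cdots t_k$ in $\cZ_T(F_n)$ is
\begin{equation}\label{eqLatticeSide}
L^{n\sum\Delta(\phi_i)}\,Z^A\big(L^nT;O_1(L^nx_1)\cdots O_k(L^nx_k)\big).
\end{equation}

Let $\Psi_j=\sum_it_i\Phi_i$ on $L^{n-j}T$, where $\Phi_i$ is translated to $L^{n-j}x_i$. The translates of $X_0$ about the marked vertices are disjoint at every stage, so \eqref{eqEigen} gives $\mathsf sR(\Psi_j)=\Psi_{j+1}$. The coefficient of $t_1\cdots t_k$ in $\cZ_T(\Psi_n)$ is $Z(T;\phi_1(x_1)\cdots\phi_k(x_k))$. As $\cZ_T$ is a fixed polynomial and $\theta\le L^{-p}$, it suffices to prove that
\begin{equation}\label{eqGoal}
e_j:=\norm{F_j-\Psi_j}\le C\theta^j\quad\text{for }0\le j\le n,
\end{equation}
with $C$ independent of $n$.

Call a polymer in $L^{n-j}T$ \emph{local} if it lies in a square of side $\frac12dL^{n-j}$. A local polymer lifts to the plane together with its neighborhood, and contains at most one marked vertex. If $Y$ is local at stage $j+1$, then every polymer in $LY$ is local at stage $j$. So by induction, starting from Proposition \ref{propExpansion}(2), on local polymers we have
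$$
F_j=K_j+\sum_it_i\lambda_i^{-j}J_j(\zeta_i),
$$
where $J_j(\zeta_i)$ is translated to $L^{n-j}x_i$. By Proposition \ref{propTuned}, the local part of $F_j-\Psi_j$ has norm at most $(\sigma+k)\theta^j$.

A polymer which is not local has more than $d/2$ blocks. So \eqref{eqGain} gives
\begin{equation}\label{eqRecursion}
e_{j+1}\le(\sigma+k)\theta^{j+1}+2^{-d/2}\norm{\mathsf sR(F_j)-\mathsf sR(\Psi_j)}_{2a}.
\end{equation}

First set all $t_i=0$, and write $F_j^0$ for the resulting activity. We have $\norm{F_0^0}\le C\sigma$. As long as $\norm{F^0_j}\le\epsilon_0/2$, the case $k=0$ of \eqref{eqRecursion} reads
$$
\norm{F^0_{j+1}}\le\sigma\theta^{j+1}+C2^{-d/2}\norm{F^0_j}.
$$
Thus if $\sigma$ is small and $d$ is large, then $\norm{F_j^0}\le\epsilon_0/2$ for all $j$.

By Proposition \ref{propExpansion} and the Cauchy estimates, $e_0$ is bounded independently of $n$ and $d$. Let $M\ge2(\sigma+k)$ be such a bound. By Proposition \ref{propAnalytic}, there is $C_2$, independent of $n$ and $d$, such that the last norm in \eqref{eqRecursion} is at most $C_2e_j$ whenever $e_j\le M$. Take $d$ so large that $C_22^{-d/2}\le\theta/2$. Then $e_j\le M\theta^j$ by induction, which is \eqref{eqGoal}.
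\end{proof}

\section{Transfer matrices and mirror images}\label{secTransfer}

\subsection{The spectrum of the transfer matrix}

The transfer matrix on a ring of $n$ sites is
$$
(\mathsf M_n)_{j_1\cdots j_n,\;l_1\cdots l_n}=\sum_{i_1,\dots,i_n}\ \prod_{s\in\Z/n}A_{i_s\,j_s\,i_{s-1}\,l_s}.
$$
For symmetric $A$ it is Hermitian. The partition function of the $n\times m$ torus is $Z^A_{n,m}=\tr\mathsf M_n^m$, and $Z^A_{n,m}=Z^A_{m,n}$ by rotation invariance.

\begin{Proposition}\label{propSpectrum}
A symmetric tensor which satisfies (1) of Theorem \ref{thmA} also satisfies (3).
\end{Proposition}

\begin{proof}
For $t>0$, put
$$
f_n(t)=\sum_i\abs{\mu_i(n)}^{nt},\qquad f(t)=\sum_ie^{-2\pi t(\Delta_i-c/12)}.
$$
These functions are convex, and $f_n(m/n)=Z^A_{n,m}$ for even $m$. By axioms (2)--(4), $f(t)$ is the amplitude of a rectangular torus of aspect ratio $t$. Hence $f(t)=f(1/t)$.

We use the following property of convex functions. Suppose that every $t$ in a dense subset of $(0,\infty)$ is the limit of a sequence $t_n$ with $f_n(t_n)\to f(t)$. Then $f_n\to f$ locally uniformly.

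For positive dyadic numbers $u,v$, statement (1) gives $f_{2^ju}(v/u)\to f(v/u)$ as $j\to\infty$. So $f_{2^ju}\to f$ locally uniformly, for each $u$.

Now let $n\to\infty$ through even integers. After passing to a subsequence, we may choose $j=j(n)$ with $n/2^j\to x\in[1,2]$. For each positive dyadic $u$,
$$
f_n(2^ju/n)=Z^A_{n,2^ju}=Z^A_{2^ju,n}=f_{2^ju}\big(n/(2^ju)\big)\longrightarrow f(x/u)=f(u/x).
$$
Hence $f_n\to f$ along the subsequence. Every sequence of even integers tending to infinity has such a subsequence, so $f_n\to f$ along all even $n$.

The function $f_n$ is the Laplace transform, evaluated at $2\pi t$, of the counting measure of the numbers $-\frac n{2\pi}\log\abs{\mu_i(n)}$. These numbers are bounded below because $f_n(1)$ is bounded. By the continuity theorem for Laplace transforms, the counting measures converge vaguely to that of the numbers $\Delta_i-c/12$. This is (3).
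\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take $A'=0$, and let $w_0\in W$ be given by Proposition \ref{propTuned}. Theorem \ref{thmConvergence} and Proposition \ref{propSpectrum} show that the resulting tensor $A$ satisfies (1)--(3).

If $\tilde A$ is symmetric and close to $A$, apply the same results with $A'=g_r(\tilde A-A)$. They produce $w\in W$ for which \eqref{eqModel} satisfies (1)--(3). That tensor equals
$$
\tilde A+g_r^{-1}E^{\otimes4}P\Big(\sum_X(w-w_0)_X\Big).
$$
This proves (4) with $N=\dim W$. The space $W$ was chosen before $E$, and $E$ may be taken as close to $1$ as we wish.
\end{proof}

\subsection{Theories without a boundary condition}

\begin{proof}[Proof of Theorem \ref{thmB}]
For a surface $\Sigma$, let $\hat\Sigma$ be obtained by sewing $\Sigma$ to its mirror image along the physical boundary. This surface has no physical boundary. For a circle $\Gamma$ put $\hat\Gamma=\Gamma\sqcup\overline\Gamma$, and for an interval let $\hat\Gamma$ be its double, which is a circle. Define
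$$
\H'(\Gamma)=\H(\hat\Gamma),\qquad Z'(\Sigma)=Z(\hat\Sigma).
$$
Doubling commutes with isometries, conformal maps and sewing. So axioms (1)--(3) hold for $Z'$, with central charge $2c$. The cylinder has generator $H\otimes1+1\otimes\overline H$, whose kernel is spanned by $\Omega\otimes\overline\Omega$. An annulus acts by a tensor product of two operators with dense image. The double of a disk with physical boundary is a sphere, whose amplitude is a positive multiple of $\norm\Omega^2$. Thus $Z'$ is a unitary Segal CFT with a boundary condition, and Theorem \ref{thmA} applies to it.

If $\phi_i$ are scaling fields of $Z$, then the $\phi_i\otimes\overline\Omega$ are scaling fields of $Z'$ with the same dimensions. Their correlation function on $T$ is $Z(T;\phi_1(x_1)\cdots\phi_k(x_k))\,\overline{Z(T)}$, while $Z'(T)=\abs{Z(T)}^2$. On a rectangular torus $Z(T)>0$, so we may divide (2) of Theorem \ref{thmA} by (1).
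\end{proof}

\section{Exponential bounds for amplitudes}\label{secEstimates}

It remains to prove Proposition \ref{propStability} and the estimate \eqref{eqDefectBound}. The sewing axiom does not allow us to cut a large region into small squares, because such cuts would cross one another and would end on state circles. We remove the crossings by punching holes, and we close up the ends by doubling.

\subsection{Flat regions}

\begin{proof}[Proof of Proposition \ref{propStability}]
Since $\abs{\chi(N(Y))}\le C\abs Y$, the dilation has norm at most $C^{\abs Y}$. So it suffices to bound $\norm{Z(\Sigma)}$, where
$$
\Sigma=LN(Y)\setminus\bigcup_i\mathring N(X_i).
$$
The boundary of $\Sigma$ lies within distance $2L\delta<1/3$ of the edges of blocks. It is straight except within that distance of the vertices. Hence it stays away from the centers of blocks, and it crosses walls at right angles and only where it is straight.

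Remove a copy of $\mathring Q$ about each block center lying in $\Sigma$, regard the new boundary circles as state circles, and call the result $\Sigma'$. There are at most $L^2\abs Y$ such centers. By the sewing axiom and Lemma \ref{lemNetwork},
$$
\norm{Z(\Sigma)}\le C^{\abs Y}\norm{Z(\Sigma')}.
$$
Let $\Sigma''$ be the closed surface obtained by sewing $\Sigma'$ to its mirror image. By axioms (1) and (2), $\norm{Z(\Sigma')}^2=Z(\Sigma'')$.

Walls meet one another only at block centers, and none of these lies in $\Sigma'$. So the walls intersect $\Sigma'$ in disjoint segments. Each segment has both ends on $\partial\Sigma'$ and meets it at right angles along a straight part. The segments therefore double to disjoint smooth circles in $\Sigma''$. These circles cut $\Sigma''$ into one possibly disconnected piece for each cell meeting $\Sigma'$, and no piece is sewn to itself.

The piece belonging to the cell about $v$ is determined by which of the four blocks at $v$ lie in $LY$ and which lie in $\bigcup X_i$. So the pieces come from a fixed finite list, up to isometry. There are at most $(L+1)^2\abs Y$ of them. By Lemma \ref{lemNetwork}, $Z(\Sigma'')\le C^{\abs Y}$.
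\end{proof}

\subsection{Regions with defects}

\begin{proof}[Proof of \eqref{eqDefectBound}]
Start with $N(X)$ and its defects. Remove a copy of $\mathring Q$ about each block center of $X$ which is not a pinned hole, and a copy of $\mathring D$ at each disk defect. Regard the new boundary circles as state circles. Let $y$ be the amplitude of the resulting surface, with the pinned holes, wall defects and tile defects still in place.

Then $k(\cS)$ is the contraction of $y$ with copies of $Z(Q)$, with $n_3$ copies of $\beta_r$, and with the vectors $w^v_{X'}$. By Lemma \ref{lemNetwork}, it is enough to show that
\begin{equation}\label{eqLast}
\norm y^2\le C^{\abs X}C_r^{\,n_1+n_2}\,\kappa^{n_1/4}\norm{A'}^{2n_2}.
\end{equation}

By axioms (1) and (2) and linearity, $\norm y^2$ is the amplitude of the double of the surface along its state circles, with each wall and tile defect inserted on both sheets. Cut the double along the walls. A wall joining two state circles doubles to a circle. A wall joining a state circle to a pinned hole doubles to an interval, and a wall joining two pinned holes doubles to two intervals.

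This expresses $\norm y^2$ as a contraction of at most $4\abs X$ vectors, one for each cell meeting $N(X)$. The operator $E-1$ is inserted on the two intervals over each wall defect, and there is a factor $g_r^{-2}$ for each pinned hole. The vectors are of three kinds.
\begin{itemize}
\item For a cell with no pinned corner, the vector is the amplitude of a surface from a finite list which is independent of $r$ and $E$.
\item For a tile defect, it is the tensor product of $A'$ with its mirror image, which has norm $\norm{A'}^2$.
\item For any other cell, it is the amplitude of a surface from a finite list which depends on $r$ but not on $E$.
\end{itemize}
There are at most $2n_1+4n_2$ pinned holes, and hence at most $8n_1+16n_2$ cells of the third kind.

Let $\kappa(r,E)$ be the largest norm obtained by applying $1-E$ to one interval factor of one amplitude in the third list. The list is finite, so $\kappa\to0$ as $E\to1$ strongly. We may assume that $\kappa\le1$.

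If a wall defect borders a tile defect, then $y=0$, since $1-E$ annihilates each factor of $A'$. Otherwise both cells bordering a wall defect are of the third kind, and we absorb its operators $E-1$ into one of them. A cell has four walls, so at least $n_1/4$ cells absorb such an operator. Each of the resulting vectors has norm at most $\kappa$. Lemma \ref{lemNetwork} now gives \eqref{eqLast}.
\end{proof}

\end{document}
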